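\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\co}{\mathcal O}
\newcommand{\fp}{\mathfrak p}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Frac}{\mathrm{Frac}}
\newcommand{\eps}{\varepsilon}

\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}

\renewcommand{\labelenumi}{(\alph{enumi})}

\begin{document}

\title[Central derivatives in higher weight]{Central derivatives of $p$-adic $L$-functions in Hida families, in all even weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that a Hida family is not split at $p$ and contains a weight two form of analytic rank one. We prove that the critical slope $p$-adic $L$-function has a simple central zero for almost every form of even weight in the family: the exceptions have bounded level, and only $O(X^{1-\delta})$ of them have weight at most $X$. The converse also holds. We assume nothing about the nondegeneracy of heights or the injectivity of Abel-Jacobi maps.
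\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $M$ be a positive integer, let $p\nmid 6M\phi(M)$ be a prime, and regard $\Q^\alg$ as a subfield of both $\C$ and $\Q_p^\alg$. Let
$$
\mathbf g=\sum_{n>0}\mathbf a(n)q^n\in R[[q]]
$$
be an $M$-new Hida family of tame level $\Gamma_0(M)$ whose residual Galois representation is absolutely irreducible. Once a critical character is chosen, each arithmetic prime $\fp\subset R$ of even weight $2m$ gives a newform $f_\fp$ of weight $2m$ and trivial character. With finitely many exceptions these newforms have the same root number. Throughout the paper we assume that this root number is $-1$.

Greenberg \cite{greenberg} conjectured that $L(s,f_\fp)$ then has a simple zero at $s=m$ for all but finitely many $\fp$. Howard \cite{howard-der} proved that a simple zero at one weight two prime, mildly generic, forces a simple zero at all but finitely many weight two primes. His argument stops at weight two. In higher weight one knows from work of Castella \cite{castella} and Ota \cite{ota} that the Heegner classes are still almost all nonzero. The central derivative, however, is the height of a Heegner cycle, and the height pairing is not known to be nondegenerate. Vigni \cite{vigni} has recently propagated analytic rank one to higher weights, assuming that archimedean heights are positive definite and that an Abel-Jacobi map is injective.

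The same obstacle occurs $p$-adically. An ordinary form has two $p$-adic $L$-functions, the unit root function $L_\alpha(s,f_\fp)$ and the critical slope function $L_\beta(s,f_\fp)$, and their central derivatives are $p$-adic heights. Generic nonvanishing theorems for $p$-adic heights are available for forms with complex multiplication \cite{bd}. For a weight two form of analytic rank one, B\"uy\"ukboduk-Pollack-Sasaki \cite{bps} proved that at least one of the two heights is nonzero, without being able to say which; see also \cite{aks}.

We prove the analogue of Howard's theorem for $L_\beta$ in every even weight. Suppose that the family is not split at $p$. If one generic weight two form in the family has analytic rank one, then
$$
\ord_{s=m}L_\beta(s,f_\fp)=1
$$
for every $\fp$ whose level is divisible by a large enough power of $p$, whatever its weight. In the finitely many remaining levels the same holds apart from $O(X^{1-\delta})$ primes of weight at most $X$, for some $\delta>0$. For these forms the order of vanishing equals the dimension of the Bloch-Kato Selmer group, as the $p$-adic Beilinson conjecture predicts. The precise statement, with its converse, is Theorem \ref{main}. It applies in particular to the Hida families of non-CM elliptic curves of analytic rank one (Corollary \ref{elliptic}).

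The functions $L_\beta(s,f_\fp)$ have slope $2m-1$, so they do not vary in a $p$-adic family, and nonvanishing cannot be spread by analytic continuation. The proof exploits this failure. A formula going back to Perrin-Riou \cite{pr93} expresses $L_\beta'(m,f_\fp)$ through three local cohomology classes, each of which does vary analytically with $\fp$. We show that if the derivative vanishes, then a fixed element $A\in\Frac(R)$ takes the value
$$
A(\fp)=\pm J_\fp\binom{2m-2}{m-1}^{-1},
$$
where $J_\fp$ is essentially a Jacobi sum. The right hand side is far from being analytic in $\fp$, and so the two sides can rarely agree.

This falls short of Greenberg's conjecture. We prove nothing about the complex derivative in weight greater than two, we do not exclude that $L_\alpha'(m,f_\fp)$ vanishes for every $\fp$, and we do not show that our exceptional set is finite.

We write $\chi$ for the $p$-adic cyclotomic character, give it Hodge-Tate weight $1$, and normalize the valuation $v$ by $v(p)=1$. As usual $t\in B_\dR^+$ is Fontaine's period and $B_e=B_{\mathrm{cris}}^{\varphi=1}$. We abbreviate $D=D_\dR$, and $H^i(\cdot)$ with no field indicated means cohomology over $\Q_p$.

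%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Hida family}
\label{sec:family}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Our references for Hida theory are \cite[\S 2]{howard-var} and \cite[\S 2]{howard-der}. The domain $R$ is finite and flat over $\Lambda=\co[[1+p\Z_p]]$, where $\co$ is the ring of integers of a finite extension of $\Q_p$. It carries a character $[\cdot]:\Z_p^\times\to R^\times$, and a \emph{critical character} is a square root $\theta:\Z_p^\times\to R^\times$ of $[\cdot]$. We fix one. If $\fp$ is an arithmetic prime we write $F_\fp$ for its residue field and $r(\fp)\in F_\fp$ for the value of $r\in R_\fp$. All arithmetic primes below have even weight $2m=2m(\fp)$. The specialization of $\theta$ at $\fp$ is
$$
z\mapsto z^{m-1}\vartheta_\fp(z)
$$
with $\vartheta_\fp$ of finite order. Let $p^{n(\fp)}$ be the conductor of $\vartheta_\fp$, and let $f_\fp$ be the newform attached to the twist of $\mathbf g(\fp)$ by $\vartheta_\fp^{-1}$. The number of $\fp$ with given $m(\fp)$ and $n(\fp)$ is bounded in terms of $n(\fp)$.

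Let $\mathbf T^\dagger$ be the self-dual twist of the Galois representation of $\mathbf g$. It is free of rank two over $R$ and has a perfect alternating pairing into $R(1)$. Over $\Q_p$ there is an exact sequence
\begin{equation}\label{ordinary}
0\to T^+\to\mathbf T^\dagger\xrightarrow{\pr}T^-\to0
\end{equation}
with $T^\pm$ free of rank one. Put $\mathbf a=\mathbf a(p)$ and $T^0=\mathrm{Hom}(T^-,T^+)=(T^+\otimes T^+)(-1)$. If $\eta$ is the unramified character sending arithmetic Frobenius to $\mathbf a$ and $\Theta=\theta\circ\chi$, then the characters of $T^+$, $T^-$, $T^0$ are
$$
\eta^{-1}\chi\Theta,\qquad \eta\Theta^{-1},\qquad \eta^{-2}\chi\Theta^2 .
$$
The equality $\mathbf a(\fp)^2=1$ holds only at finitely many arithmetic primes, all of weight two. At every other arithmetic prime $\mathbf a(\fp)$ has complex absolute value $p^{m-1/2}$. Let $R'$ be obtained from $R$ by inverting $p$ and $\mathbf a^2-1$.

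\begin{Lem}\label{invertible}
Let $T$ be one of $T^+$, $T^-$, $T^0$. Then $H^1(T)\otimes R'$ is an invertible $R'$-module, and its fiber at an arithmetic prime $\fp$ of $R'$ is $H^1(T\otimes F_\fp)$. In particular a nonzero element of it vanishes at only finitely many $\fp$.
\end{Lem}

\begin{proof}
The cohomology of $T$ is computed by a perfect complex whose formation commutes with base change. A Frobenius element in the kernel of $\chi$ acts on $T$ and on $T^*(1)$ through $\mathbf a^{\pm1}$ or $\mathbf a^{\pm2}$. So $H^0$ and $H^2$ vanish on every closed fiber of $R'$, and $H^1$ has dimension one there by the Euler characteristic formula. For the last claim, a nonzero element of a Noetherian domain lies in only finitely many primes of height one.
\end{proof}

\begin{Def}
Let $\mathbf c\in H^1(T^0)\otimes R'$ be the class of the extension (\ref{ordinary}). The family is \emph{nonsplit} if $\mathbf c\ne0$. We let $\Omega$ be the set of arithmetic primes of even weight with $\mathbf a(\fp)^2\neq1$ at which the specialization $c_\fp$ of $\mathbf c$ is nonzero.
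\end{Def}

From now on the family is assumed to be nonsplit, so $\Omega$ omits only finitely many arithmetic primes of even weight. By Ghate-Vatsal \cite{gv}, a family without complex multiplication is nonsplit if its residual representation is absolutely irreducible over $\Q(\mu_p)$. (Their $p$-distinguished hypothesis holds here, because inertia acts on the reduction of $T^0$ by an odd power of the mod $p$ cyclotomic character.)

Fix $\fp\in\Omega$, and let $V$, $V^+$, $V^-$, $V^0$ be the fibers at $\fp$ of $\mathbf T^\dagger$, $T^+$, $T^-$, $T^0$. The characters $V^+$ and $V^0$ have positive Hodge-Tate weights $m$ and $2m-1$, and neither equals $\chi$. For $W=V^+$ or $V^0$ the Bloch-Kato exponential $D(W)\to H^1(W)$ is therefore bijective, and we call its inverse $\log$. Recall that $\exp(d)$ is represented by the cocycle $g\mapsto(g-1)b$, for any $b\in W\otimes B_e$ with $b-d\in W\otimes B_\dR^+$.

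Choose such an element $b_c\in V^0\otimes B_e$ for $d=\log c_\fp$, and choose a linear section $\sigma:V^-\to V$ of $\pr$ with $(g-1)\sigma=(g-1)b_c$. Then $\tau=\sigma-b_c$ is a Galois equivariant section over $B_e$, and we get an equivariant projection
$$
\pi=1-\tau\circ\pr:V\otimes B_e\to V^+\otimes B_e .
$$
The element $\tau+\log c_\fp$ lies in $\mathrm{Hom}(V^-,V)\otimes B_\dR^+$, and $\Fil^0D(V^-)=D(V^-)$. As $\Fil^0D(V)$ is a line, it follows that
\begin{equation}\label{hodge}
\Fil^0D(V)=(\tau+\log c_\fp)\,D(V^-).
\end{equation}
We have $\pi\circ\sigma=b_c$, and $b_c$ generates $V^0\otimes t^{1-2m}B_\dR^+$ because $c_\fp\ne0$. Hence $\pr$ and $\pi$ map the $B$-pair of $V$ onto the two $B$-pairs
$$
N_\alpha=(V^-\otimes B_e,\ V^-\otimes B_\dR^+),\qquad
N_\beta=(V^+\otimes B_e,\ V^+\otimes t^{1-2m}B_\dR^+).
$$
Under Berger's equivalence \cite{berger-pairs} between $B$-pairs and $(\varphi,\Gamma)$-modules over the Robba ring $\mathcal R$, these are the quotients of $V$ by its unit root triangulation and by its critical slope triangulation.

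We recall what we need about their cohomology from \cite{nak09,nak14,kpx}. The cohomology of a $B$-pair $N=(N_e,N^+)$ is that of the mapping fiber of
$$
C^\bullet(N_e)\oplus C^\bullet(N^+)\to C^\bullet(N^+[1/t]),
$$
and it agrees with the cohomology of the $(\varphi,\Gamma)$-module. The complex of cochains with values in $N_e\cap N^+$ maps to this mapping fiber. For de Rham $N$ one has
$$
H^1(N^+[1/t])=D(N)\cdot\log\chi,\qquad H^1(N^+)=\Fil^0D(N)\cdot\log\chi ,
$$
and this defines $\exp^*:H^1(N)\to D(N)$. Each of $N_\alpha$, $N_\beta$ has Hodge-Tate weight $1-m\le0$, and has the form $\mathcal R(\delta)$ with $\delta(p)\notin p^\Z$. So for these two $B$-pairs $H^0$ and $H^2$ vanish and $\exp^*$ is bijective. Moreover $1-\varphi$ identifies their Iwasawa cohomology with the algebra of distributions on $\Z_p^\times$.

Kato's zeta element for $f_\fp$ \cite[Theorem 12.5]{kato} lies in the cyclotomic Iwasawa cohomology of $V$ over $\Q$. Its images in the Iwasawa cohomology of $N_\alpha$ and $N_\beta$ are thus two distributions. Evaluating them on the characters $\langle z\rangle^{s-m}$ defines, up to nonzero constants,
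$$
L_\alpha(s,f_\fp)\qquad\text{and}\qquad L_\beta(s,f_\fp).
$$
The first is the usual bounded $p$-adic $L$-function \cite[Theorem 16.6]{kato}. The second is the critical slope $p$-adic $L$-function of Kato and Perrin-Riou. When $f_\fp$ has level $M$ it is the function studied in \cite{lz,bps}, and it agrees with that of Pollack-Stevens \cite{ps} by \cite{hansen}; we do not use this comparison.

For a Galois module or $B$-pair $X$, let $X[\eps]$ be $X\otimes\Z_p[\eps]/(\eps^2)$ with its action twisted by $1+\eps\log\chi$. By Ochiai \cite{ochiai} there is a class in the cyclotomic Iwasawa cohomology of $\mathbf T^\dagger$ which specializes at each arithmetic prime to a nonzero multiple of Kato's element. Let
$$
\mathbf z\in H^1(\mathbf T^\dagger),\qquad \tilde{\mathbf z}\in H^1(\mathbf T^\dagger[\eps])
$$
be its local images at $p$, with specializations $z_\fp$ and $\tilde z_\fp$. For $\bullet\in\{\alpha,\beta\}$ the definitions give
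\begin{equation}\label{orders}
\begin{aligned}
\ord_{s=m}L_\bullet(s,f_\fp)\ge1&\iff z_\fp\text{ maps to $0$ in }H^1(N_\bullet),\\
\ord_{s=m}L_\bullet(s,f_\fp)\ge2&\iff \tilde z_\fp\text{ maps to $0$ in }H^1(N_\bullet[\eps]).
\end{aligned}
\end{equation}

The root number of $f_\fp$ is $-1$ for all $\fp\in\Omega$ by \cite[Lemma 6]{howard-der}. Thus $L(m,f_\fp)=0$, and Kato's reciprocity law gives $\exp^*(z_\fp)=0$. So $\pr(z_\fp)=0$ for all $\fp\in\Omega$, and $\pr(\mathbf z)=0$ over $R'$ by Lemma \ref{invertible}. Consequently there are unique classes
$$
\mathbf x\in H^1(T^+)\otimes R',\qquad \mathbf y\in H^1(T^-)\otimes R'
$$
such that $\mathbf x$ maps to $\mathbf z$ and $\pr(\tilde{\mathbf z})=\eps\mathbf y$. By (\ref{orders}) their specializations $x_\fp$ and $y_\fp$ satisfy
\begin{equation}\label{unit root}
\ord_{s=m}L_\alpha(s,f_\fp)=1\iff y_\fp\ne0.
\end{equation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
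\section{Results over $\Q_p$}
\label{sec:local}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We first express the critical slope derivative in terms of $x_\fp$, $y_\fp$ and $c_\fp$. In the crystalline case this is a form of Perrin-Riou's formula \cite{pr93}, which also underlies the comparisons of the two heights in \cite{bps,aks}. We need it for wildly ramified $\vartheta_\fp$ as well, so we give a direct proof.

\begin{Prop}\label{derivative}
For every $\fp\in\Omega$ we have $L_\beta(m,f_\fp)=0$, and
$$
L_\beta'(m,f_\fp)=0\iff \log x_\fp=\log c_\fp\cdot\exp^*y_\fp\quad\text{in }D(V^+).
$$
\end{Prop}

\begin{proof}
Put $d=\log x_\fp$ and choose $b\in V^+\otimes B_e$ with $b^+=b-d\in V^+\otimes B_\dR^+$. We may represent $\tilde z_\fp$ by a cocycle $z_0+\eps z_1$ with $z_0(g)=(g-1)b$ and $z_1(g)\in V$. In $(V\otimes B_e)[\eps]$ the coboundary of $b$ is
$$
g\mapsto (g-1)b+\eps\log\chi(g)\cdot gb .
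$$
Subtracting it from $z_0+\eps z_1$ leaves $\eps w$, where
$$
w(g)=z_1(g)-\log\chi(g)\cdot gb
$$
is a cocycle with values in $V\otimes B_e$.

We have $d\in V^+\otimes t^{-m}B_\dR^+$ and $m\le2m-1$, so $b=\pi(b)$ lies in both components of $N_\beta$. Hence the image of $\tilde z_\fp$ in $H^1(N_\beta[\eps])$ is $\eps$ times the class of $\pi\circ w$. By (\ref{orders}) this shows that $L_\beta(m,f_\fp)=0$. Since $H^0(N_\beta)=0$, the map $\eps:H^1(N_\beta)\to H^1(N_\beta[\eps])$ is injective. So $L'_\beta(m,f_\fp)=0$ if and only if $\exp^*(\pi\circ w)=0$.

Let $\partial\in D(V)$ be such that $w$ has class $\partial\cdot\log\chi$ in $H^1(V\otimes B_\dR)$. Then $\exp^*(\pi\circ w)=\pi(\partial)$. The cocycle $\pr\circ w=\pr\circ z_1$ represents $y_\fp$, so $\pr(\partial)=\exp^*y_\fp$. The cocycle
$$
w(g)+\log\chi(g)\cdot d=z_1(g)-\log\chi(g)\cdot gb^+
$$
takes values in $V\otimes B_\dR^+$, so $\partial+d\in\Fil^0D(V)$. Now (\ref{hodge}) gives
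$$
\partial+d=(\tau+\log c_\fp)\exp^*y_\fp .
$$
Applying $\pi$ we obtain $\pi(\partial)=\log c_\fp\cdot\exp^*y_\fp-\log x_\fp$.
\end{proof}

Next we recall how logarithms vary with $\fp$. Let $T$ be $T^+$ or $T^0$, and write $T=U\otimes(\kappa\circ\chi)$, where $U$ is unramified with arithmetic Frobenius acting by $\lambda^{-1}$. Thus $(\lambda,\kappa(z))$ is $(\mathbf a,z\theta(z))$ or $(\mathbf a^2,z\theta(z)^2)$. Fix a generator $u$ of the free rank one $R$-module $(U\widehat\otimes W(\mathbb F_p^\alg))^{G_{\Q_p}}$. Suppose that $\kappa$ specializes at $\fp\in\Omega$ to $z^j\psi(z)$, with $\psi$ of conductor $p^n$. Using the system of roots of unity which defines $t$, put
$$
G(\psi)=\sum_{a\in(\Z/p^n\Z)^\times}\zeta_{p^n}^a\otimes\psi(a)\in\Q_p(\mu_{p^n})\otimes_{\Q_p}F_\fp ,
$$
with $G(\psi)=1$ if $n=0$. Then $G(\psi)t^{-j}u(\fp)$ is a basis of $D(T\otimes F_\fp)$.

The Coleman map is an $R'$-linear map $\mathrm{Col}:H^1(T)\otimes R'\to\Frac(R)$ with the following property. For each class $\boldsymbol\xi$ and all but finitely many $\fp\in\Omega$,
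\begin{equation}\label{coleman}
\log\xi_\fp=\pm(j-1)!\cdot\mathcal E\cdot\mathrm{Col}(\boldsymbol\xi)(\fp)\cdot G(\psi)t^{-j}u(\fp),
\end{equation}
where
$$
\mathcal E=\left(\frac{p^{j-1}}{\lambda(\fp)}\right)^{n}\quad\text{if }n\ge1,\qquad
\mathcal E=\frac{1-p^{j-1}\lambda(\fp)^{-1}}{1-p^{-j}\lambda(\fp)}\quad\text{if }n=0 .
$$
This is the $\psi$-component of Perrin-Riou's interpolation formula \cite{pr94}, \cite[\S II]{berger-exp}, for the family of unramified characters $U$ as in \cite[\S 8.2]{klz}. There the map is defined on the Iwasawa cohomology of $U$. It descends to $H^1(T)\otimes R'$ because the second Iwasawa cohomology group of $U$ is killed by $\mathbf a^2-1$.

\begin{Prop}\label{beta}
Suppose that $\mathbf x\ne0$. There is an $A\in\Frac(R)$, equal to $0$ if $\mathbf y=0$, such that for all but finitely many $\fp\in\Omega$ the equality $L'_\beta(m,f_\fp)=0$ implies
\begin{equation}\label{exceptional}
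A(\fp)=\pm J_\fp\binom{2m-2}{m-1}^{-1}.
\end{equation}
Here $J_\fp$ is the Jacobi sum $\sum_{a\bmod p^{n(\fp)}}\vartheta_\fp(a)\vartheta_\fp(1-a)$ if $\vartheta_\fp^2\ne1$, and is an element of $F_\fp$ of valuation $0$ or $1$ otherwise.
\end{Prop}

\begin{proof}
Let $h=\langle\mathbf x,\mathbf y\rangle\in R'$ be the local Tate pairing. The maps $\exp$ and $\exp^*$ are adjoint \cite[II.1.4]{kato-lec}, so the de Rham pairing of $\log x_\fp$ with $\exp^*y_\fp$ is $\pm h(\fp)$. Suppose that $L'_\beta(m,f_\fp)=0$. Multiplying the identity of Proposition \ref{derivative} by $\log x_\fp$ gives
\begin{equation}\label{square}
(\log x_\fp)^{\otimes2}=\pm h(\fp)\cdot\log c_\fp
\end{equation}
in $D(V^+)^{\otimes2}=D(V^0(1))\cong D(V^0)$.

Write $\vartheta=\vartheta_\fp$. Apply (\ref{coleman}) to $\mathbf x$, with $(j,\psi)=(m,\vartheta)$ and some generator $u$, and to $\mathbf c$, with $(j,\psi)=(2m-1,\vartheta^2)$ and the generator $u^{\otimes2}$. Call the two Euler factors $\mathcal E_x$ and $\mathcal E_c$. Lemma \ref{invertible} and (\ref{coleman}) show that $\mathrm{Col}(\mathbf x)\neq0$. With
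$$
A=\frac{h\cdot\mathrm{Col}(\mathbf c)}{\mathrm{Col}(\mathbf x)^2},\qquad
J_\fp=\frac{\mathcal E_x^2\,G(\vartheta)^2}{\mathcal E_c\,G(\vartheta^2)},
$$
equation (\ref{square}) becomes (\ref{exceptional}) for all but finitely many $\fp$.

It remains to compute $J_\fp$. If $\vartheta^2\neq1$ then $\vartheta$ and $\vartheta^2$ have the same conductor, as $p$ is odd. In this case $\mathcal E_x^2=\mathcal E_c$, and $G(\vartheta)^2/G(\vartheta^2)$ is the Jacobi sum. If $\vartheta^2=1$ we may discard finitely many primes and assume that $m\ge2$. Then $v(\mathcal E_c)=2m-1$. For trivial $\vartheta$ we have $v(\mathcal E_x)=m$, and so $v(J_\fp)=1$. For quadratic $\vartheta$ we have $v(\mathcal E_x)=m-1$ and $G(\vartheta)^2=\pm p$, and so $v(J_\fp)=0$.
\end{proof}

To see that (\ref{exceptional}) has few solutions we need to control the valuation of its left hand side.

\begin{Lem}\label{valuations}
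Let $r\in\Frac(R)$ be nonzero.
\begin{enumerate}
\item There is a constant $C$ such that $|v(r(\fp))|\le C$ whenever $n(\fp)$ is sufficiently large.
\item For each $n_0$ there is a constant $C$ with the following property. For every integer $e\geq1$ we have $|v(r(\fp))|\le Ce$ whenever $n(\fp)\le n_0$ and $m(\fp)$ avoids a certain set of at most $C$ residue classes modulo $p^e$.
\end{enumerate}
In both cases $r$ has neither a zero nor a pole at $\fp$.
\end{Lem}

\begin{proof}
We may assume that $r\in R$. As $R$ is a domain integral over $\Lambda$, the element $r$ divides a nonzero element of $\Lambda$. By Weierstrass preparation there are then $\mu\geq 0$ and finitely many $\rho_i\in\Q_p^\alg$ with $v(\rho_i-1)>0$ such that
$$
0\le v(r(\fp))\le\mu+\sum_i v\big(\zeta\cdot(1+p)^{2m-2}-\rho_i\big),\qquad \zeta=\vartheta_\fp(1+p)^2 .
$$
If $n(\fp)\geq2$ then $\zeta$ has order $p^{n(\fp)-1}$. For large $n(\fp)$ each term of the sum is therefore $v(\zeta-1)\le1$, which proves (a). If $n(\fp)\le n_0$ there are finitely many pairs $(\zeta,\rho_i)$. For each pair, the integers $m$ for which the corresponding term exceeds $e$ are all congruent modulo $p^e$. This proves (b).
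\end{proof}

\begin{Def}\label{Def:thin}
A subset of $\Omega$ is \emph{thin} if $n(\fp)$ is bounded on it and, for some $\delta>0$, it has $O(X^{1-\delta})$ elements of weight at most $X$.
\end{Def}

A thin set has only finitely many elements of each weight. Since $n(\fp)$ is unbounded on $\Omega$, the set $\Omega$ is not thin.

\begin{Prop}\label{thin}
For any $A\in\Frac(R)$, the set $S$ of $\fp\in\Omega$ satisfying (\ref{exceptional}) is thin. It is empty if $A=0$.
\end{Prop}

\begin{proof}
The Jacobi sum divides $p^{n(\fp)}$, so in all cases $0\le v(J_\fp)\le n(\fp)+1$. In particular $J_\fp\ne0$, and we may assume that $A\neq0$.

We first evaluate $J_\fp$ when $n=n(\fp)\ge2$. Substituting $a=(1+b)/2$ gives
$$
\vartheta_\fp(4)J_\fp=\sum_{b\bmod p^n}\vartheta_\fp(1-b^2).
$$
Put $l=\lceil n/2\rceil$. The map $b'\mapsto\vartheta_\fp(1+p^lb')$ is an additive character of exact order $p^{n-l}$. So the sum over a class $b+p^l\Z$ vanishes unless $p^{n-l}$ divides $b$. The remaining terms add up to $p^{n/2}$ if $n$ is even, and to $p^{(n-1)/2}$ times a quadratic Gauss sum modulo $p$ if $n$ is odd. In both cases
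$$
(\vartheta_\fp(4)J_\fp)^4=p^{2n}.
$$
Now $\theta(4)\in R^\times$ specializes to $4^{m-1}\vartheta_\fp(4)$. Setting $B=(\theta(4)A)^4$, we find for $\fp\in S$ with $n\ge2$ that
\begin{equation}\label{rational}
B(\fp)=p^{2n}\left(4^{m-1}\Big/\binom{2m-2}{m-1}\right)^4 .
\end{equation}
This is a rational number, and as a real number it is at least $p^{2n}$.

Suppose that $\fp_i\in S$ and $n(\fp_i)\to\infty$. By Lemma \ref{valuations}(a) the rational numbers $B(\fp_i)$ are $p$-adically bounded. After passing to a subsequence they converge to some $q\in\Q_p$. The values of $B-q$ at the $\fp_i$ then tend to zero, so $B-q=0$ by Lemma \ref{valuations}(a) again. Thus the rational numbers $B(\fp_i)$ are all equal. By (\ref{rational}) they tend to infinity in $\mathbb R$, a contradiction. Hence $n(\fp)$ is bounded on $S$.

We now count the elements of $S$ with $m\le p^N$. Each value of $m$ occurs a bounded number of times, so it is enough to count values of $m$. Let $1\le e\le N$. By Lemma \ref{valuations}(b) and (\ref{exceptional}) there is a constant $C'$ such that, apart from $O(p^{N-e})$ values of $m$,
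\begin{equation}\label{few carries}
v\binom{2m-2}{m-1}\le C'e .
\end{equation}
By Kummer's theorem $v\binom{2a}{a}$ is the number of carries in the addition $a+a$ in base $p$. Every digit of $a$ larger than $p/2$ produces a carry, so
$$
\sum_{0\le a<p^N}2^{-v\binom{2a}{a}}\le\left(\frac{p+1}2+\frac{p-1}4\right)^N=\left(\frac{3p+1}4\right)^N .
$$
Therefore (\ref{few carries}) has at most $2^{C'e}\big((3p+1)/4\big)^N$ solutions with $m\le p^N$. Since $(3p+1)/4<p$, taking $e=\lceil\gamma N\rceil$ with $\gamma>0$ small enough makes both contributions $O(p^{(1-\delta)N})$ for some $\delta>0$.
\end{proof}

\begin{Cor}\label{local main}
If $\mathbf x\ne0$ then $L_\beta(s,f_\fp)$ has a simple zero at $s=m$ for all $\fp\in\Omega$ outside a thin set. If in addition $\mathbf y=0$, the set of exceptions is finite.
\end{Cor}

\begin{proof}
Combine Propositions \ref{derivative}, \ref{beta} and \ref{thin}.
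\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Results over $\Q$}
\label{sec:global}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

It remains to relate the condition $\mathbf x\neq0$ to complex $L$-functions. Let $\mathrm{Gen}_2(\theta)$ be the set of weight two primes which are generic in the sense of \cite[Definition 2]{howard-der}. It contains every weight two prime with $\vartheta_\fp^2\neq1$, and every weight two prime for which $f_\fp$ has level $M$. Let $\Omega_0\subset\Omega$ be the set of primes with $m(\fp)>1$ and $\vartheta_\fp$ trivial. This set is infinite, and $f_\fp$ has level $M$ for $\fp\in\Omega_0$.

Call a quadratic imaginary field $K$ \emph{admissible} if every prime dividing $2Mp$ splits in $K$ and the residual representation is absolutely irreducible over $K$. Write $\epsilon_K$ for its character and fix a place $\wp$ of $K$ above $p$. By \cite{bfh}, for each $f_\fp$ of root number $-1$ there is an admissible $K$ with $L(m,f_\fp\otimes\epsilon_K)\ne0$. For admissible $K$ let $\mathfrak Z\in H^1(K,\mathbf T^\dagger)$ be Howard's big Heegner point, as in \cite[\S 3]{howard-der}. For $\fp\in\Omega_0$ let $\mathrm{Hg}_\fp\in H^1_f(K,V)$ be the Abel-Jacobi class of the classical Heegner cycle for $f_\fp$ and $K$. We use three known facts, valid for $\fp\in\Omega_0$.
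\begin{itemize}
\item[(i)] The specialization $\mathfrak Z_\fp$ is a nonzero multiple of $\mathrm{Hg}_\fp$. This is due to Castella \cite{castella} and Ota \cite{ota}; see also \cite{disegni}.
\item[(ii)] The localization of $\mathrm{Hg}_\fp$ at $\wp$ is nonzero if and only if $x_\fp\ne0$ and $L(m,f_\fp\otimes\epsilon_K)\neq0$. Indeed, Bertolini-Darmon-Venerucci \cite[Theorem B]{bdv} prove that, up to a nonzero constant, the square of the logarithm of this localization is the logarithm of Kato's class times the algebraic part of $L(m,f_\fp\otimes\epsilon_K)$.
\item[(iii)] If $L_\alpha'(m,f_\fp)\neq0$ and $L(m,f_\fp\otimes\epsilon_K)\ne0$ then $\mathrm{Hg}_\fp\ne0$. This follows from Nekov\'a\v r's $p$-adic Gross-Zagier formula \cite{nekovar}; see also \cite{shnidman}.
\end{itemize}

\begin{Prop}\label{global}
The following are equivalent:
\begin{enumerate}
\item $f_\fp$ has analytic rank one for some $\fp\in\mathrm{Gen}_2(\theta)$;
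\item $\mathbf x\ne0$;
\item $\mathbf x\neq0$ or $\mathbf y\ne0$.
\end{enumerate}
\end{Prop}

\begin{proof}
Assume (a). By \cite[Theorem 8]{howard-der} we may take $\fp\in\Omega$ with $\vartheta_\fp^2\ne1$. Choose an admissible $K$ with $L(1,f_\fp\otimes\epsilon_K)\ne0$. Then $\mathfrak Z_\fp\neq0$ by \cite[Proposition 3]{howard-der}. This class comes from the Kummer map, so it lies in $H^1_f(K,V)$. By Gross-Zagier \cite{gz} and Kolyvagin-Logachev \cite{kl}, that group is spanned by the class of a point of infinite order on the abelian variety attached to $f_\fp$. The Hecke field of $f_\fp$ is totally real, so by \cite{bsw} the $p$-adic logarithm of this point is nonzero in the component of each embedding of the Hecke field into $\Q_p^\alg$. Hence $\mathfrak Z_\fp$ has nonzero localization at $\wp$.

By Lemma \ref{invertible} and its proof, $H^1(\mathbf T^\dagger)\otimes R'$ is a projective $R'$-module with fibers $H^1(V)$. The localization of $\mathfrak Z$ at $\wp$ is nonzero in one fiber, and hence in all but finitely many. In particular it is nonzero at some prime of $\Omega_0$. Now (i) and (ii) show that $\mathbf x\ne0$. Thus (a) implies (b), and (b) clearly implies (c).

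Assume (c). By Lemma \ref{invertible} there is a $\fp\in\Omega_0$ with $x_\fp\neq0$ or $y_\fp\neq0$. Choose an admissible $K$ with $L(m,f_\fp\otimes\epsilon_K)\neq0$. Then $\mathrm{Hg}_\fp\ne0$, by (ii) in the first case and by (\ref{unit root}) and (iii) in the second. So $\mathfrak Z_\fp\neq0$ by (i). By \cite[Corollary 5]{howard-der}, the product $L(s,f_{\mathfrak q})L(s,f_{\mathfrak q}\otimes\epsilon_K)$ has a simple zero at $s=1$ for all but finitely many $\mathfrak q\in\mathrm{Gen}_2(\theta)$. The first factor vanishes there because its root number is $-1$, and (a) follows.
\end{proof}

We can now prove the main theorem.

\begin{Thm}\label{main}
Suppose that the Hida family is nonsplit and has root number $-1$. The following are equivalent:
\begin{enumerate}
\item there is a $\fp\in\mathrm{Gen}_2(\theta)$ for which $f_\fp$ has analytic rank one;
\item there is a $\fp\in\Omega$ for which $L_\alpha(s,f_\fp)$ or $L_\beta(s,f_\fp)$ has a simple zero at $s=m$;
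\item $L_\beta(s,f_\fp)$ has a simple zero at $s=m$ for all $\fp\in\Omega$ outside a thin set.
\end{enumerate}
When they hold,
$$
\ord_{s=m}L_\beta(s,f_\fp)=\dim H^1_f(\Q,\mathbf T^\dagger\otimes F_\fp)=1
$$
for all $\fp\in\Omega$ outside a thin set. Moreover, for at least one $\bullet\in\{\alpha,\beta\}$, the function $L_\bullet(s,f_\fp)$ has a simple zero at $s=m$ for all but finitely many $\fp\in\Omega$.
\end{Thm}

\begin{proof}
If (a) holds then $\mathbf x\neq0$ by Proposition \ref{global}, and (c) follows from Corollary \ref{local main}. Condition (c) implies (b) because $\Omega$ is not thin. If (b) holds at $\fp$, then (\ref{unit root}) and Proposition \ref{derivative} show that $x_\fp$ and $y_\fp$ are not both zero. Then (a) follows from Proposition \ref{global}.

Now suppose that the conditions hold, so that $x_\fp\neq0$ for all but finitely many $\fp\in\Omega$. For such a $\fp$ the image of Kato's element in $H^1(\Q,V)$ is nonzero. Kato's bound \cite[Theorems 12.4 and 12.5]{kato}, localized at the augmentation ideal, then shows that this image spans $H^1(\Q,V)$. It lies in $H^1_f(\Q,V)$ because its localization at $p$ comes from $H^1(V^+)$. So the Selmer group has dimension one. For the last assertion, take $\bullet=\alpha$ if $\mathbf y\neq0$, using (\ref{unit root}) and Lemma \ref{invertible}, and take $\bullet=\beta$ if $\mathbf y=0$, using Corollary \ref{local main}.
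\end{proof}

\begin{Cor}\label{elliptic}
Let $E/\Q$ be an elliptic curve of conductor $M$ and analytic rank one, without complex multiplication. Let $p\nmid6M\phi(M)$ be an ordinary prime for which $E[p]$ is irreducible. Then all the conclusions of Theorem \ref{main} hold for the Hida family of $E$, with the critical character which is trivial at $E$.
\end{Cor}

\begin{proof}
Being odd and irreducible, $E[p]$ is absolutely irreducible. The prime $\fp$ corresponding to $E$ lies in $\mathrm{Gen}_2(\theta)$ and has $\mathbf a(\fp)^2\ne1$. So the family has root number $-1$ and satisfies (a). By \cite[IV, A.2.4]{serre} the representation $V_p(E)$ does not split over $\Q_p$. Thus $c_\fp\neq0$ and the family is nonsplit.
\end{proof}

Proposition \ref{global}, and with it the implication (b)$\implies$(a), only assembles known results. The generic dimension of the Selmer group was also known under (a) \cite{howard-der}. What is new is the implication (a)$\implies$(c), which rests on Propositions \ref{beta} and \ref{thin}. The corresponding statement for the unit root function is the assertion that $\mathbf y\ne0$. Our argument works whether or not $\mathbf y$ vanishes, and it leaves that question open.

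\end{document}
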